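# A K3 surface satisfying weak approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the K3 surface $y^2=(x_1^3-x_1)(x_2^3-x_2)$ satisfies weak approximation over $\mathbb Q(i)$. We also give infinitely many geometrically distinct K3 surfaces over number fields that satisfy weak weak approximation. On each of these, a group of automorphisms acts transitively on the points modulo every ideal prime to a fixed integer. All results are unconditional.

## 1. Introduction

A smooth projective variety $X$ over a number field $k$ satisfies *weak approximation* if $X(k)$ is dense in $\prod_v X(k_v)$. It satisfies *weak weak approximation* if this holds after finitely many places are omitted.

Van Luijk [vL] proved that rational points are Zariski dense on a K3 surface attached to Heron triangles, by using a group law to produce infinitely many rational curves. He stressed how little was known about the relation between the geometry and the arithmetic of K3 surfaces. The central conjecture on that relation is now Skorobogatov's [Sk]: the rational points of a K3 surface over a number field should be dense in its Brauer–Manin set. Much of the work on it concerns the existence of points, for example [HS]. The strongest previous results on their distribution are of three kinds.

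* **Zariski density.** It holds on every elliptic K3 surface after a finite field extension (Bogomolov–Tschinkel [BT1]).
* **The Hilbert property**, a consequence of weak weak approximation. It was proved for $x^4+y^4=z^4+w^4$ by Corvaja–Zannier [CZ]. It was extended to large classes of elliptic K3 surfaces by Demeio [De] and Gvirtz-Chen–Mezzedimi [GM].
* **Density at one place.** Real density is known in examples [KW, LMvL]. Swinnerton-Dyer [SD] proved $2$-adic density for some diagonal quartics, and Pannekoek [Pa] proved $p$-adic density for some Kummer surfaces. The recent preprint [Ku] obtains $p$-adic density on split Kummer surfaces for a set of primes of density one, and in one example for every prime.

To my knowledge, no K3 surface over a number field was known to satisfy weak weak approximation, and neither was any other non-uniruled variety of positive dimension. In particular, the density predicted by Skorobogatov was not known for any K3 surface with a rational point.

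For $\lambda\ne0,1$, put $f(x)=x(x-1)(x-\lambda)$ and let $E_\lambda$ be the elliptic curve $y^2=f(x)$. Let $X_\lambda$ be the Kummer surface of $E_\lambda\times E_\lambda$. It is the K3 surface birational to $y^2=f(x_1)f(x_2)$.

**Theorem 1.** *The K3 surface*
$$X_{-1}:\quad y^2=(x_1^3-x_1)(x_2^3-x_2)$$
*satisfies weak approximation over $\mathbb Q(i)$. In particular, Skorobogatov's conjecture holds for it.*

The right triangle with legs $x^2-1$ and $2x$ has area $x^3-x$. So $X_{-1}$ is the classical surface of pairs of right triangles with equal area.

Weil restriction from $\mathbb Q(i)$ to $\mathbb Q$ preserves rational points and adelic points. This gives the following consequence.

**Corollary.** *There is a smooth projective fourfold over $\mathbb Q$ with trivial canonical bundle that has a rational point and satisfies weak approximation.*

**Theorem 2.** *Let $K$ be any imaginary quadratic field. Suppose that $E_\lambda$ has complex multiplication by the ring of integers of $K$, and put $k=K(\lambda)$. There are an integer $N\geq1$ and a smooth projective model $\mathcal X$ of $X_\lambda$ over $B=\mathcal O_k[1/N]$ such that:*

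1. *$\operatorname{Aut}_B(\mathcal X)$ acts transitively on $\mathcal X(B/\mathfrak a)$ for every nonzero ideal $\mathfrak a\subset B$;*
2. *$X_\lambda(k)$ is dense in $\prod_{v\nmid N}X_\lambda(k_v)$, archimedean places included.*

The transcendental lattice of this surface has discriminant $4|\operatorname{disc}K|$. Theorem 2 therefore gives infinitely many geometrically distinct K3 surfaces with weak weak approximation.

Part 1 is a K3 analogue of strong approximation for the Markoff surface, proved modulo all large primes by Bourgain–Gamburd–Sarnak [BGS] and Chen [Ch]. Analogous questions for K3 surfaces were studied in [FLST].

Over $\mathbb Q$ we obtain simultaneous approximation at infinitely many places, without assuming complex multiplication.

**Theorem 3.** *Let $\lambda\in\mathbb Q\setminus\{0,1\}$. Let $\Sigma$ be the set of primes $p\ge5$ such that $\lambda$ and $1-\lambda$ are $p$-adic units, and neither $E_\lambda\bmod p$ nor its quadratic twist has a subgroup $(\mathbb Z/n)^2$ of $\mathbb F_p$-points with $n\ge3$. Then $X_\lambda(\mathbb Q)$ is dense in $\prod_{p\in\Sigma}X_\lambda(\mathbb Q_p)$.*

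At a supersingular prime $p\geq5$, such an $n$ would divide $p+1$, and also $p-1$ by the Weil pairing. So $\Sigma$ contains all but finitely many supersingular primes, and is infinite by [El]. For $\lambda=-1$ it contains every prime $p\equiv3\pmod4$ with $p\geq7$.

**Method.** The group $\mathrm{SL}_2(\operatorname{End}E)$ acts on the Kummer surface of $E\times E$. If two local points $P,Q$ lie in a cyclic $\operatorname{End}E$-module, this action moves $(P,Q)$ towards the rational curve $(E\times0)/\pm1$. Cyclicity was used at a single prime in [Pa], and rational curves were moved by endomorphisms over finite fields in [BT2].

The difficulty is that the matrices needed at different places satisfy incompatible congruences. We overcome it with an involution that exchanges $(E\times 0)/\pm1$ with an exceptional curve. On the $v$-adic points of that exceptional curve, a matrix acts only through its $v$-adic component. This lets us move a point at one place while fixing it at the others.

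We do not obtain a K3 surface with weak weak approximation over $\mathbb Q$ itself, and Theorem 2 makes no claim about proper extensions of $k$. Standard facts about elliptic curves are used as in [Si].

## 2. An involution of the Kummer surface

Let $k$ be a number field and $\lambda\in k\setminus\{0,1\}$. Write $E=E_\lambda$, $A=E\times E$ and $X=X_\lambda$. The ring $\mathcal O$ is either $\mathbb Z$ or, in the *CM case*, the ring of integers of an imaginary quadratic field $K\subset k$ acting on $E$. We normalise the action so that $\alpha\in\mathcal O$ acts on $\operatorname{Lie}E$ as multiplication by $\alpha$.

The surface $X$ is the quotient by $-1$ of the blow-up of $A$ along $A[2]$. It has sixteen exceptional curves $e_\tau$, for $\tau\in A[2]$, all defined over $k$. Its other points are called *non-exceptional* and are written $\pm(P,Q)$.

Let $z=-x/y$ be the usual parameter at $0\in E$, and let $z_1,z_2$ be the resulting parameters on $A$. Translation identifies each $e_\tau$ with $\mathbb P(\operatorname{Lie}A)$, on which we use the coordinate $s=z_1/z_2$. Two groups act on $X$:

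* translations by $A[2]$ permute the $e_\tau$ and preserve $s$;
* a matrix $g\in\mathrm{SL}_2(\mathcal O)$ maps $e_\tau$ to $e_{g\tau}$ by the Möbius transformation $g$.

For $0\neq T\in E[2]$, consider the following curves in $A$:
$$Q=0,\qquad P=0,\qquad P=Q,\qquad P-Q=T.$$
The images of their strict transforms are smooth rational curves $c,\ c',\ \Delta,\ \ell_T$ on $X$, respectively. Each meets four exceptional curves, once each and transversally. Whenever two of the displayed curves meet, they do so transversally at a point of $A[2]$. Hence $c,c',\Delta,\ell_T$ are pairwise disjoint.

Put $e=e_{(0,0)}$ and $o=e\cap c$. On $c$ we use the coordinate $x=x(P)$, so that $o$ is $x=\infty$. The curves $c,c',\Delta$ meet $e$ at $s=\infty,0,1$, respectively.

**Lemma 4.** *Let $T,T'\in E[2]$ be distinct and nonzero. There is an involution $\sigma_{T,T'}$ of $X$ over $k$ that fixes $o$, exchanges $c$ with $e$, and exchanges $e_{(T,0)}$ with $c'$. The induced map $c\to e$ is*
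$$s=\frac{x-x(T)}{x(T')-x(T)}.$$

*Proof.* The divisor
$$F=e+c+e_{(T,0)}+\ell_T+e_{(0,T)}+c'$$
is a hexagon of $(-2)$-curves, in the order written. Thus $F$ is nef and $F^2=0$. The curve $S_1=\Delta$ meets $F$ once, on $e$. The curve $S_2=e_{(T',0)}$ meets $F$ once, on $c$. In particular, the class of $F$ is primitive.

On a K3 surface in characteristic zero, a primitive nef class of square zero is the fibre class of a genus one fibration [Hu, Ch. 2, Prop. 3.10]. So $|F|$ defines such a fibration over $k$, with sections $S_1$ and $S_2$.

The map $\xi\mapsto S_1+S_2-\xi$ is an involution of the generic fibre. Since $X$ is a K3 surface, it extends to an automorphism $\sigma_{T,T'}$. This automorphism preserves $F$ and exchanges $S_1$ with $S_2$. It therefore exchanges $e$ with $c$, fixes their intersection, and exchanges their other neighbours in the hexagon. It follows that the points $x=\infty,x(T),x(T')$ of $c$ go to $s=\infty,0,1$. ∎

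For a systematic study of the automorphisms of such surfaces, see [KK].

Let $T_0,T_1,T_\lambda$ be the points of order two, indexed by their $x$-coordinates. Put $\sigma=\sigma_{T_0,T_1}$, so that $\sigma\colon c\to e$ is $s=x$. Let
$$\Gamma\subset\operatorname{Aut}_k(X)$$
be the group generated by $\mathrm{SL}_2(\mathcal O)$, the translations by $A[2]$, and the six involutions $\sigma_{T,T'}$.

## 3. Three preliminary lemmas

Write $\mathbb F_v$ for the residue field at a finite place $v$, and $q_v$ for its cardinality. Let $\widehat{\mathcal O}$ be the profinite completion of $\mathcal O$.

**Lemma 5.**

1. *$\mathrm{SL}_2(\mathcal O)$ is dense in $\mathrm{SL}_2(\widehat{\mathcal O})$.*
2. *If $P,Q$ lie in a cyclic $\widehat{\mathcal O}$-module, then $g(P,Q)$ has second coordinate zero for some $g\in\mathrm{SL}_2(\widehat{\mathcal O})$.*
3. *If that module is a finite module $\mathcal O/\mathfrak b$, and $\mathfrak a$ is a nonzero ideal prime to $\mathfrak b$, we can choose $g\in\mathrm{SL}_2(\mathcal O)$ with $g\equiv1\pmod{\mathfrak a}$.*

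*Proof.* Over a finite commutative ring, $\mathrm{SL}_2$ is generated by elementary matrices. This gives (1). The ring $\widehat{\mathcal O}$ is a product of discrete valuation rings, and of any two elements of such a ring one divides the other. This gives (2). Part (3) follows by the Chinese remainder theorem. ∎

**Lemma 6.** *In the CM case, every finite $\mathcal O$-submodule of $E(\bar k)$ is cyclic. If $v$ is a place of good reduction above the prime $\mathfrak p\subset\mathcal O$, the same is true of $E(\overline{\mathbb F}_v)$, and $E(\overline{\mathbb F}_v)[\mathfrak p]=0$.*

*Proof.* Let $\mathfrak l\subset\mathcal O$ be a prime above $l$. Choose $\alpha\in\mathfrak l$ with $\mathrm N\alpha/\mathrm N\mathfrak l$ prime to $l$. In either characteristic, the number of geometric points of $\ker\alpha$ divides $\deg\alpha=\mathrm N\alpha$. So there are at most $\mathrm N\mathfrak l$ points killed by $\mathfrak l$. A finite $\mathcal O$-module with this property for all $\mathfrak l$ is cyclic.

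If $\mathfrak l=\mathfrak p$, then $\alpha$ is inseparable modulo $v$, so the inequality is strict. An $\mathcal O/\mathfrak p$-vector space with fewer than $\mathrm N\mathfrak p$ elements is zero. ∎

All our approximating points will lie on rational curves. Let $\mathcal C\subset X(k)$ be the union of the sets $\varphi(\mathbb P^1(k))$, over all nonconstant $k$-morphisms $\varphi\colon\mathbb P^1\to X$. For a finite set $S$ of places, put
$$X_S=\prod_{v\in S}X(k_v),\qquad Z_S=\text{the closure of }\mathcal C\text{ in }X_S.$$
The set $Z_S$ is compact and $\Gamma$-invariant. Weak approximation on $\mathbb P^1$ shows that, for every such $\varphi$,
$$\prod_{v\in S}\varphi(\mathbb P^1(k_v))\subset Z_S.\tag{1}$$

**Lemma 7.** *Suppose that $k$ is totally imaginary. Let $S$ be a nonempty finite set of finite places, and let $S'$ be its union with the set of archimedean places. If $Z_S=X_S$, then $Z_{S'}=X_{S'}$.*

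*Proof.* Take nonempty open sets $\Omega_v\subset X(k_v)$ for $v\in S'$, and shrink them to avoid the exceptional curves. Choose a nonconstant $\varphi$ such that $\varphi(\mathbb P^1(k_v))$ meets $\Omega_v$ for every $v\in S$. Write $\varphi(t)=\pm(P(t),Q(t))$ generically. By symmetry we may assume that $x(P(t))$ is nonconstant. For positive integers $a,b$, the formula
$$\varphi_{a,b}(t)=\pm\big((1+a)P(t),\ Q(t)+bP(t)\big)$$
defines a nonconstant $k$-morphism $\mathbb P^1\to X$.

The points of $E$ over a $p$-adic field form a profinite group. Hence there is an integer $M\geq1$ such that $\varphi_{a,b}(\mathbb P^1(k_v))$ still meets $\Omega_v$ for all $v\in S$ whenever $M$ divides $a$ and $b$.

At a complex place $v$, choose nonempty open sets $V_1,V_2\subset E(\mathbb C)$ with $\pm(V_1\times V_2)\subset\Omega_v$. Choose a disc $D$ on which $P$ and $Q$ have holomorphic lifts $\tilde P,\tilde Q$ to the universal cover $\mathbb C$ of $E(\mathbb C)$.

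Since $P(D)$ is open, $(1+a)P(D)=E(\mathbb C)$ for large $a$. So $(1+a)P(D')\subset V_1$ for some smaller disc $D'$. By Rouché's theorem, $(\tilde P+\tilde Q/b)(D')$ contains a fixed disc for all large $b$. Therefore $Q+bP$ maps $D'$ onto $E(\mathbb C)$ for large $b$.

Choose $a$, and then $b$, to be multiples of $M$ that are large enough for every complex place. Now apply (1) to $\varphi_{a,b}$. ∎

## 4. Separating the places

In Sections 4 and 5, **$k$ is the fraction field of $\mathcal O$**. Thus $\widehat{\mathcal O}=\prod_w\mathcal O_w$, where $\mathcal O_w$ is the ring of integers of $k_w$.

For a finite place $v$ and a continuous character $\chi\colon\operatorname{Gal}(\bar k_v/k_v)\to\{\pm1\}$, put
$$E_v^\chi=\{P\in E(\bar k_v):\gamma P=\chi(\gamma)P\text{ for all }\gamma\}.$$
This is the group of $k_v$-points of a quadratic twist of $E$. It contains $E[2]$. Every non-exceptional point of $X(k_v)$ is $\pm(P,Q)$ with $P,Q\in E_v^\chi$, for a unique $\chi$.

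The group $E_v^\chi$ is a profinite $\widehat{\mathcal O}$-module, so it is the product of its $w$-primary parts. By the logarithm, it has an open submodule isomorphic to $\mathcal O_v$. Its $w$-primary part is therefore finite for $w\ne v$, and its $v$-primary part is a finitely generated $\mathcal O_v$-module of rank one.

**Proposition 8.** *Let $S$ be a finite set of finite places, and let $w\in S$ with $w\nmid2$. Assume that:*

*(a) $E_w^\chi/E[2]$ is a cyclic $\widehat{\mathcal O}$-module for every $\chi$;*

*(b) the $w$-primary part of $E_v^\chi$ is zero for every $v\in S\setminus\{w\}$ and every $\chi$.*

*Then $Z_S=X(k_w)\times Z_{S\setminus\{w\}}$.*

*Proof.* The action of $\mathrm{SL}_2(\mathcal O)$ on the set $X(k_v)$ extends to $\mathrm{SL}_2(\widehat{\mathcal O})$. On non-exceptional points we use the module structure of $E_v^\chi$. On the exceptional curves, a matrix acts on the index $\tau$ through $\mathrm{SL}_2(\mathcal O/2)$ and on the coordinate $s$ through $\mathrm{SL}_2(\mathcal O_v)$.

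For each $\xi\in X(k_v)$, the map $g\mapsto g\xi$ is continuous. By Lemma 5(1), the diagonal action of $\mathrm{SL}_2(\widehat{\mathcal O})$ therefore preserves the closed set $Z_S$.

Let $\mathcal G\subset\prod_{v\in S}\operatorname{Sym}(X(k_v))$ be the group generated by $\Gamma$ and $\mathrm{SL}_2(\widehat{\mathcal O})$. It preserves $Z_S$. Let $\mathcal N$ be the normal closure in $\mathcal G$ of the factor $\mathrm{SL}_2(\mathcal O_w)$ of $\mathrm{SL}_2(\widehat{\mathcal O})$.

Let $v\in S\setminus\{w\}$. By (b), $\mathrm{SL}_2(\mathcal O_w)$ fixes the non-exceptional points of $X(k_v)$. It fixes the exceptional points because $w\nmid2$ and $w\ne v$. Hence **$\mathcal N$ acts trivially on $X(k_v)$**.

We claim that **$\mathcal N$ acts transitively on $X(k_w)$**. Let $Y\subset X(k_w)$ be the $\mathcal N$-orbit of $o$. Since $\mathcal N$ is normal, any element of $\mathcal G$ that sends one point of $Y$ into $Y$ preserves $Y$. We use this repeatedly.

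* The group $\mathrm{SL}_2(\mathcal O_w)$ is transitive on $e(k_w)=\mathbb P^1(k_w)$, so $e(k_w)\subset Y$. Since $\mathrm{SL}_2(\widehat{\mathcal O})$ preserves $e(k_w)$, it preserves $Y$.
* The involution $\sigma$ fixes $o$, so it preserves $Y$. Hence $c(k_w)\subset Y$.
* For $T\in E[2]$, translation by $(T,0)$ preserves $c$, so it preserves $Y$. Conjugating by $\mathrm{SL}_2(\mathbb Z)$, we see that translation by $(0,T)$ does too. Thus all of $A[2]$ preserves $Y$.

In particular, $Y$ contains every exceptional point. Let $\pm(P,Q)$ be non-exceptional. By (a) and Lemma 5(2), some $g\in\mathrm{SL}_2(\widehat{\mathcal O})$ sends $(P,Q)$ to a pair $(P',T)$ with $T\in E[2]$. A translation then moves the point onto $c$. So $\pm(P,Q)\in Y$, which proves the claim.

By compactness, the projection $Z_S\to Z_{S\setminus\{w\}}$ is surjective. Its fibres are $\mathcal N$-invariant, so each of them is all of $X(k_w)$. ∎

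Call a finite place *good* if $2$, $\lambda$ and $1-\lambda$ are units there. The next lemma shows that, in a finite set of good places, a place $w$ of largest norm satisfies (b).

**Lemma 9.** *Let $v$ be good, and consider the reduction map $E_v^\chi\to E(\overline{\mathbb F}_v)$.*

1. *Its kernel is $v$-primary.*
2. *If $\chi$ is ramified, its image is $E[2]$. Otherwise its image lies in the group of $\mathbb F_v$-points of $E$ or of its quadratic twist.*
3. *Its image has zero $w$-primary part whenever $w\nmid2$ and $q_w\ge q_v$.*

*Proof.* The kernel lies in the formal group, on which the elements of the prime ideal $v$ act topologically nilpotently. This gives (1). Inertia acts trivially on reductions, which gives (2).

The image contains $E[2]$ and has order at most $(\sqrt{q_v}+1)^2<4q_v$. A nonzero $w$-primary part would force its order to be at least $4q_w$. This gives (3). ∎

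**Proof of Theorem 3.** Take $\mathcal O=\mathbb Z$ and $p\in\Sigma$. By Lemma 9 and the definition of $\Sigma$, the prime-to-$p$ part of $E_p^\chi/E[2]$ is cyclic.

By Lemma 9(3), the $p$-primary part of $E_p^\chi$ lies in the formal group over an extension of $\mathbb Q_p$ of degree at most two. Since $2<p-1$, that group is torsion-free [Si, IV.6.1]. So the $p$-primary part is isomorphic to $\mathbb Z_p$, and (a) holds at $p$.

For a finite set $S\subset\Sigma$, apply Proposition 8 to the largest prime of $S$ and use induction. This gives $Z_S=X_S$. ∎

## 5. Proof of Theorem 1

Now $k=\mathbb Q(i)$, $\mathcal O=\mathbb Z[i]$, and $E$ is $y^2=x^3-x$, with $[i](x,y)=(-x,iy)$. Put $\pi=1+i$, and let $v_2$ be the corresponding place, so that $k_{v_2}=\mathbb Q_2(i)$. Every other finite place is good.

**Step 1. For $w\ne v_2$, every $E_w^\chi$ is cyclic.**

The primary parts away from $w$ are finite, so they are cyclic by Lemma 6. The $w$-primary part has rank one. It suffices to show that it is torsion-free.

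Let $\varpi$ generate the prime $w$. By Lemma 6, the reduction of $[\varpi]$ is purely inseparable of degree $q_w$. So $E[\varpi]$ lies in the formal group, and $[\varpi](z)/z$ has constant term $\varpi$ and Weierstrass degree $q_w-1$. The nonzero points of $E[\varpi]$ therefore satisfy $w(z)=1/(q_w-1)$. Since $q_w\ge5$, none of them is defined over an extension of $k_w$ of degree at most two.

**Step 2. Every $E_{v_2}^\chi$ is $v_2$-primary.**

The $j$-invariant is integral, so each quadratic twist has good or additive reduction at $v_2$. An elliptic curve over $\mathbb F_2$ has at most five points, and the component group of an additive fibre has order at most four. So the odd part of $E_{v_2}^\chi$ has order at most five.

If this $\mathbb Z[i]$-module is nonzero, it is killed by $1+2i$ or $1-2i$. A nonzero point $P$ of it then satisfies $2P=\pm[i]P$. Its coordinate $x\in\mathbb Q_2(i)$ therefore satisfies
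$$\frac{(x^2+1)^2}{4(x^3-x)}=-x,\qquad\text{that is,}\qquad 5x^4-2x^2+1=0.$$
Hence $x^2=(1\pm2i)/5$. Taking norms shows that $1/5$ is a square in $\mathbb Q_2$, which is false.

**Step 3. We have $Z_{\{v_2\}}=X(k_{v_2})$.**

Non-exceptional points are dense, so it suffices to treat a point $\pm(P,Q)$ with $P,Q\in E_{v_2}^\chi$. By Step 2 and Lemma 6,
$$E_{v_2}^\chi\cong\mathcal O_{v_2}\oplus E[\pi^j]\quad\text{for some }j\ge2.\tag{2}$$
The $k$-point $P_0=(i,1-i)$ satisfies $2P_0=(0,0)$, which is killed by $\pi$. So $P_0\in E[\pi^3]\setminus E[2]$.

Suppose first that $\chi\ne1$. Then $P_0\notin E_{v_2}^\chi$, so $j=2$ and $E_{v_2}^\chi/E[2]$ is cyclic. An element of $\mathrm{SL}_2(\widehat{\mathcal O})$ followed by a translation moves $\pm(P,Q)$ onto $c$. These operations preserve $Z_{\{v_2\}}$, as in the proof of Proposition 8. By (1), that set contains $c(k_{v_2})$. So it contains $\pm(P,Q)$.

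Now suppose that $\chi=1$, and put $M=E(k_{v_2})$. We use the conic
$$D:\quad x_1^2+x_1x_2+x_2^2=1,$$
a component of a member of the pencil $f(x_1)=t^2f(x_2)$ used in [KW]. It contains $(1,0)$, so $D\cong\mathbb P^1_k$. On $D$ we have $f(x_1)=f(x_2)$. We therefore get a nonconstant $k$-morphism
$$\varphi\colon D\to X,\qquad (x_1,x_2)\mapsto\pm\big((x_1,y),(x_2,y)\big),\quad\text{where } y^2=f(x_1).$$

By Hensel's lemma, $r^2+r+2=0$ has a root $r\in\mathbb Z_2$ with $r\equiv5\pmod8$. The point $(i,ir)$ lies on $D$. Its image under $\varphi$ is $\pm(P_0,Q_0)$, where $Q_0=(ir,1-i)$.

We claim that $P_0$ and $Q_0$ generate $M$ over $\mathcal O_{v_2}$. Consider the descent homomorphism [Si, X.1.4]
$$\delta\colon M\to k_{v_2}^\times/k_{v_2}^{\times2},\qquad (x,y)\mapsto x\quad(x\ne0).$$
Since $-1$ is a square, $\delta\circ[i]=\delta$. Hence $\delta$ vanishes on $\pi M$. Since $2i=\pi^2$, we have $\delta(P_0)=2$ and $\delta(Q_0)=10$.

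An element of $\mathbb Q_2^\times$ is a square in $\mathbb Q_2(i)$ exactly when it lies in $\pm\mathbb Q_2^{\times2}$. None of $2,5,10$ does. So $P_0$ and $Q_0$ are independent in $M/\pi M$, which has order four by (2). Nakayama's lemma proves the claim.

Thus $(P,Q)=g_0(P_0,Q_0)$ for some matrix $g_0\in M_2(\mathcal O_{v_2})$. Approximate $g_0$ by $g\in M_2(\mathcal O)$ with $\det g\ne0$. The isogeny $g$ induces a rational self-map of $X$, and $g\circ\varphi$ extends to a nonconstant $k$-morphism $D\to X$. Its value at $(i,ir)$ can be made arbitrarily close to $\pm(P,Q)$. By (1), $\pm(P,Q)\in Z_{\{v_2\}}$.

**Step 4. Conclusion.**

Let $S$ be a finite set of finite places containing $v_2$. If $S\neq\{v_2\}$, choose $w\in S\setminus\{v_2\}$ of largest norm. Hypothesis (a) of Proposition 8 holds by Step 1. Hypothesis (b) holds by Lemma 9 and Step 2. Induction, starting from Step 3, gives $Z_S=X_S$. Lemma 7 adds the complex place. This proves Theorem 1. ∎

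## 6. Proof of Theorem 2

We are now in the CM case with $k=K(\lambda)$. Section 4 does not apply, because local groups can have higher rank over $\mathcal O$ and several places can lie above one prime of $\mathcal O$. We first prove transitivity over residue fields and then lift it.

### 6.1. Translations along $e$ and $c$

For $\alpha\in\mathcal O$, let $u_\alpha(P,Q)=(P+\alpha Q,Q)$. This automorphism fixes $c$ pointwise and acts on $e$ by $s\mapsto s+\alpha$.

Put $\beta=\sigma\,\sigma_{T_0,T_\lambda}$. By Lemma 4, $\beta$ preserves both $c$ and $e$, and acts on $e$ by $s\mapsto\lambda s$. Let $U\subset\Gamma$ be generated by the elements $\beta^ju_\alpha\beta^{-j}$, for $j\in\mathbb Z$ and $\alpha\in\mathcal O$. Put $R=\mathcal O[\lambda,\lambda^{-1}]$. Then:

* $U$ fixes $c$ pointwise and induces on $e$ all the translations $s\mapsto s+r$ with $r\in R$;
* $\sigma U\sigma$ fixes $e$ pointwise and induces on $c$ all the translations $x\mapsto x+r$ with $r\in R$.

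Choose a positive multiple $N$ of $6\operatorname{disc}k$ such that $\lambda$ and $1-\lambda$ are units of $B=\mathcal O_k[1/N]$, and $R[1/N]=B$. This is possible because $R$ spans $k$ over $\mathbb Q$.

The Kummer construction over $B$ gives a smooth projective model $\mathcal X$. Since $2$ is invertible, its fibres are the Kummer surfaces of the reductions of $A$. The groups $\mathrm{SL}_2(\mathcal O)$ and $A[2]$ act on $\mathcal X$. After enlarging $N$, so do the six involutions of Lemma 4. Then $\Gamma$ acts on $\mathcal X$, and all the formulas above hold over $B$.

For each nonzero ideal $\mathfrak a\subset B$, the map $R\to B/\mathfrak a$ is surjective. Let $\rho\in\mathrm{SL}_2(\mathbb Z)$ act on $e$ by $s\mapsto-1/s$. The groups $U$ and $\rho U\rho^{-1}$ induce all elementary matrices on $e(B/\mathfrak a)=\mathbb P^1(B/\mathfrak a)$. Hence
$$\text{the stabiliser of }e\text{ in }\Gamma\text{ is transitive on }e(B/\mathfrak a).\tag{3}$$

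### 6.2. Transitivity over residue fields

**Proposition 10.** *For every finite set $S$ of nonzero primes of $B$, the group $\Gamma$ is transitive on $\prod_{v\in S}\mathcal X(\mathbb F_v)$.*

*Proof.* Fix $v\in S$, above the prime $\mathfrak p\subset\mathcal O$. Let $H\subset\Gamma$ be the subgroup fixing $o$ modulo every prime of $S\setminus\{v\}$. By induction on $|S|$, it suffices to prove that the orbit $Y=Ho\subset\mathcal X(\mathbb F_v)$ is all of $\mathcal X(\mathbb F_v)$.

Let $m$ be the product of the rational primes below $S$. It is odd. The group $H$ contains every $\sigma_{T,T'}$, and every matrix in $\mathrm{SL}_2(\mathcal O)$ congruent to $1$ modulo $m$. By (3), $e(\mathbb F_v)\subset Y$. Applying $\sigma$ gives $c(\mathbb F_v)\subset Y$.

*Non-exceptional points.* Let $\xi=\pm(P,Q)\in\mathcal X(\mathbb F_v)$, with $P,Q\in E(\overline{\mathbb F}_v)$. By Lemma 6, $P$ and $Q$ generate a finite module $\mathcal O/\mathfrak b$ with $\mathfrak b$ prime to $\mathfrak p$. By Lemma 5(3), there is $g\in\mathrm{SL}_2(\mathcal O)$ with
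$$g\equiv1\pmod{\mathfrak p},\qquad g\xi\in c(\mathbb F_v).$$
The point $g\xi$ is non-exceptional, so its $x$-coordinate is finite. Choose $u\in\sigma U\sigma$ sending $g\xi$ to the point $a=c\cap e_{(T_0,0)}$, which has $x=0$.

By Lemma 5(1), there is $g'\in\mathrm{SL}_2(\mathcal O)$ with
$$g'\equiv g^{-1}\pmod m,\qquad g'\equiv1\pmod2.$$
Since $\mathfrak p\mid m$, we have $g'\equiv1\pmod{2\mathfrak p}$. So $g'$ fixes every exceptional point modulo $v$, and in particular it fixes $a$. Therefore $h=g'ug$ sends $\xi$ to $a$.

Since $u$ fixes $e$ pointwise, $h$ acts on $e$ as $g'g$, which is the identity modulo $m$. Thus $h\in H$. As $a\in c(\mathbb F_v)\subset Y$, we conclude that $\xi\in Y$.

*Exceptional points.* Let $\xi\in e_\tau(\mathbb F_v)$ with $\tau\ne0$. By Lemmas 5(3) and 6, some matrix congruent to $1$ modulo $m$ sends $\tau$ to a pair $(T,0)$. So we may assume that $\tau=(T,0)$. If $\xi\in c$, we are done.

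The conjugate of $U$ by translation by $\tau$ fixes $c$ pointwise, so it lies in $H$. It is transitive on $e_\tau(\mathbb F_v)\setminus c$. It therefore suffices to find one point of this set in $Y$.

Choose $T'\in E[2]\setminus\{0,T\}$. The involution $\sigma_{T,T'}\in H$ maps this set onto $c'(\mathbb F_v)\setminus e$. The latter set has $q_v\ge5$ points, of which only three are exceptional. Its other points lie in $Y$ by the first case. ∎

### 6.3. Lifting

Let $m>1$ be a squarefree integer prime to $N$. We show by induction on $n$ that $\Gamma$ is transitive on $\mathcal X(B/m^n)$. The ring $B/m$ is a product of fields, so the case $n=1$ is Proposition 10.

Let $L$ be the fibre above $o$ of the map
$$\mathcal X(B/m^{n+1})\to\mathcal X(B/m^n).$$
It suffices to show that the stabiliser of $o\bmod m^n$ is transitive on $L$. Since $\mathcal X$ is smooth and $e,c$ meet transversally, taking $o$ as origin identifies $L$ with
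$$(T_oe\oplus T_oc)\otimes_B(m^nB/m^{n+1}B).\tag{4}$$
Suppose that $h\in\Gamma$ fixes $o$ modulo $m^n$ and has identity differential at $o$ modulo $m$. Then $h$ acts on (4) as translation by $h(o)$.

Take $\alpha\in m^n\mathcal O$. Let $o'$ be the point $s=0$ of $e$. We claim that $u_\alpha$ has identity differential at $o'$ modulo $m$.

Work modulo a prime of $B$ above $p\mid m$. Since $z(-P)=-z(P)$, formal coordinates on the Kummer surface at $o'$ are
$$s=z_1/z_2,\qquad t=z_2^2.$$
As $p\mid\alpha$, we have $[\alpha](z)=O(z^p)$ in characteristic $p$. So $u_\alpha$ fixes $t$ and sends $s$ to $s+O(z_2^{p-1})$. Since $p\ge5$, this is $s+O(t^2)$, which proves the claim.

Now $\beta$ fixes $o'$, and $\rho(o')=o$. Hence
$$h=\rho\,\beta^ju_\alpha\beta^{-j}\rho^{-1}$$
has identity differential at $o$ modulo $m$. It sends $o$ to the point of $e$ where $-1/s=\lambda^j\alpha$. As $j\in\mathbb Z$ and $\alpha\in m^n\mathcal O$ vary, the elements $\lambda^j\alpha$ generate the additive group $m^nB/m^{n+1}B$. So these automorphisms generate all translations along the first summand of (4). Their conjugates by $\sigma$ generate all translations along the second. This completes the induction.

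Every nonzero ideal $\mathfrak a\subset B$ contains some such $m^n$. The map $\mathcal X(B/m^n)\to\mathcal X(B/\mathfrak a)$ is surjective by smoothness. This proves part 1 of Theorem 2.

Finally, let $S$ be the set of places dividing $m$. By properness,
$$X_S=\varprojlim_n\mathcal X(B/m^n),$$
so every $\Gamma$-orbit is dense in $X_S$. Since $o\in\mathcal C$, we get $Z_S=X_S$. The field $k$ contains $K$ and so is totally imaginary. Lemma 7 adds the archimedean places. As $m$ was arbitrary, this proves part 2. ∎
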